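\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Product formulas of polylogarithmic length]{Product formulas of polylogarithmic length by interpolation at a Doob--Martin boundary point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of approximating $e^{H_1+\cdots+H_L}$ by a single product of exponentials of real multiples of the individual summands. The best previous bound known to us for the number of factors needed to achieve error $\varepsilon$ comes from Suzuki's recursion and grows like $\exp(O(\sqrt{\log(1/\varepsilon)}))$. We show that $O(L\log^2(1/\varepsilon)\log\log(1/\varepsilon))$ factors suffice when $\sum_l\|H_l\|\le1$. The coefficients are explicit and are the same in every Banach algebra, and no such formula can have fewer than a constant multiple of $\log(1/\varepsilon)/\log\log(1/\varepsilon)$ factors. It follows that product formulas alone simulate quantum evolution with a cost that is polylogarithmic in the precision. We regard a product formula as a weighted word and the exact exponential as a point of the Doob--Martin boundary of words. This point lies on an analytic curve through the alternating words, and we recover it from other points of the curve by an interpolation formula that uses only products and inverses. We also show that there are formulas of exact order $k$ with at most $Lk^{4+\log_2k}$ factors.
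\end{abstract}

\maketitle

\section{Introduction}

Suppose that a machine has two motors, $a$ and $b$, and that only one of them can be switched on at any moment. There is an obvious way to imitate running both for one unit of time: run $a$ for time $1/n$, then $b$ for time $1/n$, and repeat this $n$ times. If running the motors for time $t$ has the effects $e^{tH_a}$ and $e^{tH_b}$, where $H_a$ and $H_b$ are matrices, then the schedule $abab\cdots ab$ has the effect $(e^{H_a/n}e^{H_b/n})^n$. This differs from $e^{H_a+H_b}$ by $O(1/n)$. Making the schedule palindromic improves the error to $O(1/n^2)$, and that is the best possible rate as long as the motors only run forwards.

One can do better if the motors may also run backwards. A \emph{product formula} for $H=H_1+\cdots+H_L$ is an approximation of $e^H$ by
\[
e^{c_1H_{x_1}}e^{c_2H_{x_2}}\cdots e^{c_nH_{x_n}},
\]
where the indices $x_i$ and the real numbers $c_i$ do not depend on the $H_l$. Such formulas, also called splitting methods, are basic tools in numerical analysis \cite{BCM} and in quantum simulation \cite{Lloyd,CSTWZ}. Suzuki \cite{Suzuki} and Yoshida \cite{Yoshida} built formulas of every order $k$ with a number of factors that is exponential in $k$. By optimizing over $k$, Berry, Ahokas, Cleve and Sanders \cite{BACS} showed that error $\varepsilon$ can be reached with
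\[
\exp\bigl(O\bigl(\sqrt{\log(1/\varepsilon)}\bigr)\bigr)
\]
factors. Simulation algorithms with a cost polynomial in $\log(1/\varepsilon)$ were found later \cite{BCCKS,Taylor,LC}, but they are not product formulas and they use auxiliary qubits. The same dependence on $\varepsilon$ can be had by combining several product formulas linearly \cite{LKW} or by extrapolating the results of several experiments \cite{RWW,WW}. As far as we know, it has remained open whether a single product can achieve it.

We show that it can. When $\sum_l\|H_l\|\le1$ there is an explicit product formula with error at most $\varepsilon$ and
\[
O\bigl(L\log^2(1/\varepsilon)\log\log(1/\varepsilon)\bigr)
\]
factors (Theorem~\ref{main}). An easy lower bound shows that this is within a square of optimal, up to powers of $\log\log(1/\varepsilon)$. For unitary evolution over a time $T\ge\log(1/\varepsilon)$, the number of factors can be taken to be $O_\eta(LT\log^{1+\eta}(T/\varepsilon))$ for any $\eta>0$ (Theorem~\ref{quantum}).

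Our construction can be described in the setting of Choi and Evans \cite{CE}, where a word is replaced by its table of sub-word counts, so that finite words and their limits become points of a single space. The effect of a schedule is the generating function of its sub-word counts. The exact exponential is the generating function of the boundary point to which uniformly random words converge. We observe that this boundary point is an ordinary point of an analytic curve that passes through the alternating words, so it can be found by interpolation instead of by passing to a limit.

There are two obstacles. First, interpolation normally uses linear combinations, whereas we may only concatenate and reverse words. Secondly, the interpolation nodes correspond to words repeated a non-integer number of times. We deal with both in the same way. We sample a continuous object along a grid to get a word, and we note that shifting the grid by one whole step merely relabels the letters. Analyticity then forces the sub-word counts to be almost unaffected by fractional shifts as well. This invariance under relabeling loosely resembles the exchangeability in \cite{CE}. The proofs do not, however, rely on the theorems of that paper.

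Several ingredients have precedents. The curve that we use, together with Chebyshev nodes, appears in the work of Rendon, Watkins and Wiebe \cite{RWW}, who interpolate measured quantities classically and obtain fractional powers by quantum signal processing. The cancellation in alternating products at Chebyshev points is a relative of Uhrig's dynamical decoupling \cite{Uhrig}, whose validity for noncommuting operators was proved by Yang and Liu \cite{YL}. The exponentially weak dependence on a fast phase is familiar from Neishtadt's averaging theorem \cite{Neishtadt}, and our cutoff function is that of Takahasi and Mori \cite{TM}.

Finally, one may ask for sub-word counts that are exactly, rather than approximately, correct up to length $k$. This is what it means for a formula to have order $k$. Here we reduce the number of factors from exponential to quasi-polynomial in $k$ (Theorem~\ref{exact}) by adapting an argument of Dud\'ik and Schulman \cite{DS}. We do not know whether polynomially many suffice.

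\section{Background on sub-word counts and the Doob--Martin boundary}

Write $\binom uv$ for the number of times the word $v$ occurs as a (not necessarily contiguous) sub-word of $u$. The Markov chain studied in \cite{CE} inserts one letter $a$ and one letter $b$ at random at each step. If $u$ has $n$ letters of each kind and $v$ has $m\le n$ letters of each kind, then its Doob--Martin kernel is
\[
K(v,u)=\binom{2m}{m}\binom uv\Big/\binom nm^2 .
\]
It is shown there that the boundary points correspond to the pairs $(\mu,\nu)$ of probability measures on $[0,1]$ whose average is Lebesgue measure $\lambda$. At such a point the kernel is $\binom{2m}m$ times the probability that $v$ is spelled out when $m$ independent points from $\mu$, marked $a$, and $m$ independent points from $\nu$, marked $b$, are read from left to right. At the point $(\lambda,\lambda)$ the kernel is identically $1$.

We need a version of these counts in which letters carry real weights. Put $[L]:=\{1,\ldots,L\}$, with $L\ge2$. Throughout, $\cB$ is a complex Banach algebra with a unit of norm one, products are ordered so that the index increases from left to right, and $C$ denotes absolute constants.

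\begin{defn}
A \emph{weighted word} of length $n$ is a sequence $w=(x_1,c_1)\cdots(x_n,c_n)$ with $x_i\in[L]$ and $c_i\in\bR$. For an ordinary word $v$ from the alphabet $[L]$, set
\[
\langle w,v\rangle:=\sum\prod_{i=1}^n\frac{c_i^{m_i}}{m_i!},
\]
where the sum is over those $(m_1,\ldots,m_n)\in\bN_0^n$ for which $x_1^{m_1}\cdots x_n^{m_n}=v$. Given $H_1,\ldots,H_L\in\cB$, set $w(H):=\prod_{i=1}^ne^{c_iH_{x_i}}$.
\end{defn}

With $H:=\sum_lH_l$ and $H_v:=H_{v_1}\cdots H_{v_{|v|}}$, we have
\[
w(H)=\sum_v\langle w,v\rangle H_v,\qquad e^H=\sum_v\frac{1}{|v|!}H_v .
\]

\begin{rem}\label{boundary}
Take the alphabet $\{a,b\}$, and suppose that the weights are positive and sum to $1$ for each of the two letters. Lay down intervals of lengths $c_1/2,\ldots,c_n/2$ in order along $[0,1]$. Let $\mu$ and $\nu$ be uniform on the intervals belonging to $a$ and to $b$, respectively. The kernel at the boundary point $(\mu,\nu)$ is then $|v|!\,\langle w,v\rangle$. Thus $w$ is a good product formula when its kernel is close to that of $(\lambda,\lambda)$.
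\end{rem}

\begin{defn}
Let $\cA$ be the Banach algebra of formal series $f=\sum_vf(v)\,v$ with $\|f\|:=\sum_vL^{-|v|}|f(v)|<\infty$, multiplied by concatenation. The \emph{discrepancy} of $w$ is
\[
\Delta(w):=\sum_vL^{-|v|}\Bigl|\langle w,v\rangle-\frac1{|v|!}\Bigr|.
\]
\end{defn}

Equivalently, $\Delta(w)=\|w(H)-e^H\|$ when $\cB=\cA$ and $H_l$ is the one-letter word $l$. In that case $\sum_l\|H_l\|=1$.

\begin{rem}\label{lower}
If $w$ has length $n$ and $v$ is an alternating word of length $n+1$, then $\langle w,v\rangle=0$. Hence
\[
\Delta(w)\ge L^{-(n+1)}/(n+1)! .
\]
\end{rem}

\begin{rem}
Negative weights are essential (compare \cite{Sheng}). Take the alphabet $\{a,b\}$, suppose that all $c_i>0$, and put $\Lambda:=\sum_ic_i$, $\sigma(a):=1$ and $\sigma(b):=-1$. Let $h$ be the continuous function on $[0,\Lambda]$ that starts at $0$ and has slope $\sigma(x_i)$ on successive intervals of length $c_i$. Then
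\[
\frac{\Lambda^3}{12n^2}\le\sum_i\frac{c_i^3}{12}\le\int_0^\Lambda h(s)^2\,ds
=2\sum_{|v|=3}\sigma(v_1)\sigma(v_2)\langle w,v\rangle\le16\,\Delta(w).
\]
Because $|\Lambda-2|\le2\Delta(w)$, it follows that $\Delta(w)\ge1/(192n^2)$.
\end{rem}

\section{An analytic curve through the alternating words}

\begin{defn}
A \emph{step} is an entire function $S:\bC\to\cB$ such that, for all $t\in\bC$,
\[
S(-t)S(t)=1\qquad\text{and}\qquad\|S(t)-1\|\le e^{|t|}-1 .
\]
\end{defn}

In particular, $S(0)=1$ and $\|S(t)^{\pm1}\|\le e^{|t|}$.

\begin{ex}\label{strang}
If $(x_1,c_1)\cdots(x_n,c_n)$ is a palindrome and $\sum_i|c_i|\,\|H_{x_i}\|\le1$, then $t\mapsto\prod_ie^{tc_iH_{x_i}}$ is a step. The basic case is Strang's formula
\[
S_2(t):=e^{tH_1/2}\cdots e^{tH_L/2}\,e^{tH_L/2}\cdots e^{tH_1/2},
\]
which is a step with $S_2'(0)=H$ whenever $\sum_l\|H_l\|\le1$.
\end{ex}

\begin{lem}\label{curve}
Let $S$ be a step. There is a $\cB$-valued function $\Xi$, holomorphic near the disc $|y|\le\frac14$, such that $\|\Xi(y)\|\le3$ on this disc, $\Xi(0)=S'(0)$, and
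\[
S(t)=\exp\bigl(t\,\Xi(t^2)\bigr),\qquad|t|\le\tfrac12 .
\]
Moreover, $\|S(t)-S(t')\|\le8|t-t'|$ for $|t|,|t'|\le1$.
\end{lem}

\begin{proof}
For $|t|<\log2$ we have $\|S(t)-1\|<1$. So $\log S(t)$ is defined by the usual series, is holomorphic, and has norm at most $-\log(2-e^{|t|})$. It is an odd function of $t$ because $S(-t)=S(t)^{-1}$. It therefore has the form $t\,\Xi(t^2)$, with $\Xi(0)=S'(0)$. On the circle $|y|=\frac14$ we have $\|\Xi(y)\|\le-2\log(2-\sqrt e)<3$, and the maximum principle applies. Cauchy's estimate gives $\|S'(t)\|\le e^2<8$ for $|t|\le1$, which is the last claim.
\end{proof}

\begin{defn}
For $|t|\le\frac12$ and $\zeta\in\bC$, set $S(t)^\zeta:=\exp(\zeta t\,\Xi(t^2))$.
\end{defn}

This agrees with the usual power when $\zeta\in\bZ$, and $\|S(t)^\zeta\|\le e^{3|t||\zeta|}$.

\begin{rem}
The curve $g(y):=\exp\Xi(y)$ satisfies $g(t^2)=S(t)^{1/t}$ and $g(0)=e^{S'(0)}$. Take $\cB=\cA$, $L=2$ and $S=S_2$. Then $g(n^{-2})$ is the table of sub-word counts of an alternating word for each integer $n\ge2$, while $g(0)$ is the table belonging to the boundary point $(\lambda,\lambda)$.
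\end{rem}

\section{Interpolation by products and inverses}

The next result expresses the value of an analytic curve at $0$ through its values elsewhere, using only group operations.

\begin{prop}\label{interp}
Let $N\in\bN$, $y_*>0$ and $\rho\ge2$. Suppose that $g$ is holomorphic near the disc $|y|\le\rho y_*$, takes invertible values in $\cB$, and satisfies $\|g(y)^{\pm1}\|\le M$ on this disc. Put $y_j:=y_*\sin^2\frac{\pi j}{2N}$. Then
\[
\Bigl\|g(0)-\prod_{j=1}^{2N-1}g(y_j)^{(-1)^{j+1}}\Bigr\|\le8\Bigl(\frac{M^2}{\rho}\Bigr)^N .
\]
\end{prop}

\begin{proof}
Set $\omega:=e^{i\pi/N}$ and $Y(z):=y_*(2-z-z^{-1})/4$. Then $Y(e^{i\alpha})=y_*\sin^2(\alpha/2)$, and $|Y(z)|\le\rho y_*$ on the annulus $\rho^{-1}\le|z|\le\rho$. For $j\in\bZ$ put $\gamma_j(z):=g(Y(\omega^jz))$, and define
\[
\Phi(z):=\gamma_0(z)-\prod_{j=1}^{2N-1}\gamma_j(z)^{(-1)^{j+1}} .
\]
The function $\Phi$ is holomorphic near the annulus. Since $M\ge1$, its norm there is at most $2M^{2N}$. We need to bound $\Phi(1)$.

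We claim that $\Phi(z)=0$ whenever $z^{2N}=-1$. Such a point has the form $z=e^{i\pi(q+1/2)/N}$ with $q\in\bZ$. The sequence
\[
f_j:=\gamma_j(z)^{(-1)^{j+1}}=g\Bigl(y_*\sin^2\frac{\pi(j+q+\frac12)}{2N}\Bigr)^{(-1)^{j+1}},\qquad j\in\bZ,
\]
has period $2N$. For $0\le r\le2N-1$, the indices $-q+r$ and $-q+2N-1-r$ give the same argument of $g$ and have opposite parity. The corresponding terms are therefore inverse to each other. Cancelling from the middle outwards, we get
\[
f_{-q}f_{-q+1}\cdots f_{-q+2N-1}=1 .
\]
A cyclic rearrangement of a product is conjugate to that product, so $f_0f_1\cdots f_{2N-1}=1$ as well. Because $f_0=\gamma_0(z)^{-1}$, this is the claim.

The zeros of $z^N+z^{-N}$ are simple and are exactly the points just considered. Hence $\Phi(z)/(z^N+z^{-N})$ is holomorphic near the annulus. On both boundary circles we have $|z^N+z^{-N}|\ge\rho^N-\rho^{-N}\ge\rho^N/2$. The maximum principle gives $\|\Phi(1)\|/2\le4M^{2N}\rho^{-N}$.
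\end{proof}

\begin{ex}
For $N=3$ the proposition says that, as $y\to0$,
\[
g(0)=g(\tfrac14y)\,g(\tfrac34y)^{-1}\,g(y)\,g(\tfrac34y)^{-1}\,g(\tfrac14y)+O(y^3).
\]
\end{ex}

\section{Fractional powers of a step}

For the curve $g(t^2)=S(t)^{1/t}$, the factors in Proposition~\ref{interp} are in general not integer powers of a step. We now approximate fractional powers by genuine products of steps. The tool is the fact that a nearly periodic function which is bounded on a tall rectangle is nearly constant near its middle.

\begin{lem}\label{periodic}
Let $m\ge1$ and $\theta\in[-\frac12,\frac12]$. Suppose that the $\cB$-valued function $P$ is holomorphic near the rectangle
\[
R:=\{\zeta:|\Re\zeta-\tfrac\theta2|\le\tfrac12,\ |\Im\zeta|\le m\}.
\]
Suppose also that $\|P\|\le M$ on $R$ and that $\|P(\zeta+1)-P(\zeta)\|\le\delta$ for $\zeta$ on the left side of $R$. Then
\[
\|P(\theta)-P(0)\|\le\frac\delta2+5Me^{-6m}.
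\]
\end{lem}

\begin{proof}
We may assume that $\theta\ne0$. The function
\[
k(\zeta):=\pi\cot\pi(\zeta-\theta)-\pi\cot\pi\zeta=\frac{\pi\sin\pi\theta}{\sin\pi(\zeta-\theta)\,\sin\pi\zeta}
\]
has period $1$. Its only poles in $R$ are at $\theta$ and $0$, with residues $1$ and $-1$. Thus
\[
P(\theta)-P(0)=\frac1{2\pi i}\oint_{\partial R}P(\zeta)k(\zeta)\,d\zeta .
\]
Recall that $|\sin\pi(x+iy)|^2=\sin^2\pi x+\sinh^2\pi y$. On the horizontal sides we have $|k|\le\pi/\sinh^2\pi m$, so together they contribute at most $M/\sinh^2\pi m\le5Me^{-6m}$.

On the vertical sides both sines have squared modulus
\[
\cos^2\tfrac{\pi\theta}2+\sinh^2\pi y\ge\tfrac12\cosh2\pi y,\qquad y=\Im\zeta .
\]
These two sides are traversed in opposite directions and $k$ is periodic. Their joint contribution is therefore at most
\[
\frac\delta{2\pi}\int_{-\infty}^\infty\frac{2\pi\,dy}{\cosh2\pi y}=\frac\delta2 .\qedhere
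\]
\end{proof}

\begin{defn}
For an integer $m\ge3$, set
\[
\chi_m(s):=\frac1{1+\exp(-\sinh\frac s{2m})},\qquad J_m:=\lceil2m\log(25m)\rceil,\qquad\tau_m:=\frac m{20J_m}.
\]
\end{defn}

Note that $J_m\ge8m$, so $\tau_m\le\frac1{160}$. Note also that $0<\chi_m<1$ on $\bR$.

\begin{lem}\label{ramp}
The function $\chi_m$ is holomorphic near the strip $|\Im s|\le m$, and $|\chi_m|\le2$ on this strip. If $s$ is in the strip and $\Re s\ge J_m$, then
\[
|1-\chi_m(s)|=|\chi_m(-s)|\le2e^{-6m}.
\]
\end{lem}

\begin{proof}
Write $s/(2m)=x+iy$, so that $|y|\le\frac12$, and put
\[
u:=\sinh(x+iy)=\sinh x\cos y+i\cosh x\sin y .
\]
We have $\cos y\ge\frac12$ and $|\sin y|\le\frac12$. If $|\Re u|\ge1$, then $|1+e^{-u}|\ge1-e^{-1}>\frac12$. Otherwise $|\sinh x|<2$, so $|\Im u|\le\sqrt5/2<\pi/2$ and $\Re(1+e^{-u})\ge1$. This proves the first assertion.

For the second, observe that $1-\chi_m(s)=\chi_m(-s)=e^{-u}\chi_m(s)$. If $\Re s\ge J_m$, then $e^x\ge25m$. Hence $\sinh x\ge12m$ and $\Re u\ge6m$.
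\end{proof}

\begin{prop}\label{fractional}
Let $S$ be a step and let $m\ge3$. For $t\in[-\tau_m,\tau_m]$ put
\[
X(\zeta):=\prod_{j=-J_m}^{J_m}S\bigl(t\chi_m(j+\zeta)\bigr),\qquad V_m(t,\theta):=X(0)^{-1}X(\theta).
\]
Then, for $\theta\in[-\frac12,\frac12]$,
\[
\|V_m(t,\theta)-S(t)^\theta\|\le e^{-4m}.
\]
Moreover, $V_m(t,\theta)$ is a product of $4J_m+2$ factors $S(c)$, where the numbers $c\in[-|t|,|t|]$ depend only on $m$, $t$ and $\theta$.
\end{prop}

\begin{proof}
The last assertion follows from $S(c)^{-1}=S(-c)$. We drop the subscript $m$ and apply Lemma~\ref{periodic} to $P(\zeta):=X(\zeta)S(t)^{-\zeta}$.

Put $Q(\zeta):=\prod_{j=-J+1}^{J}S(t\chi(j+\zeta))$. For $\zeta\in R$, Lemma~\ref{ramp} shows that $X(\zeta)^{\pm1}$ and $Q(\zeta)$ have norm at most
\[
e^{2\tau(2J+1)}\le e^{6\tau J}=e^{0.3m}.
\]
Also $\|S(t)^{\pm\zeta}\|\le e^{3\tau(m+1)}\le e^{0.3m}$. We may thus take $M=e^{0.6m}$.

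Replacing $\zeta$ by $\zeta+1$ relabels the factors of $X$, removing one at the left end and adding one at the right end:
\[
X(\zeta)=S\bigl(t\chi(\zeta-J)\bigr)\,Q(\zeta),\qquad X(\zeta+1)=Q(\zeta)\,S\bigl(t\chi(\zeta+J+1)\bigr).
\]
Consequently,
\[
P(\zeta+1)-P(\zeta)=\bigl[Q(\zeta)E_+-E_-Q(\zeta)\bigr]S(t)^{-\zeta},
\]
where
\[
E_+:=S\bigl(t\chi(\zeta+J+1)\bigr)S(t)^{-1}-1,\qquad E_-:=S\bigl(t\chi(\zeta-J)\bigr)-1 .
\]
On the left side of $R$ we have $-1<\Re\zeta<0$, so both $\zeta+J+1$ and $J-\zeta$ have real part at least $J$. Lemmas~\ref{curve} and~\ref{ramp}, together with $\|S(t)^{-1}\|\le2$, give $\|E_+\|\le32\tau e^{-6m}$ and $\|E_-\|\le16\tau e^{-6m}$. Since $48\tau\le1$, we may take $\delta=e^{-5.4m}$.

Lemma~\ref{periodic} now yields $\|P(\theta)-P(0)\|\le6e^{-5.4m}$. Finally,
\[
V(t,\theta)-S(t)^\theta=X(0)^{-1}\bigl(P(\theta)-P(0)\bigr)S(t)^\theta .
\]
This has norm at most $6e^{-4.8m}$, which is less than $e^{-4m}$ for $m\ge3$.
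\end{proof}

\section{Construction of short product formulas}

We combine the two preceding sections. The parameters $\beta$ and $t_*$ are left free because we will choose them differently in Section~\ref{example}.

\begin{prop}\label{assemble}
Let $N\in\bN$, $\beta>0$ and $0<t_*\le\tau_{3N}$. There are numbers $c_1,\ldots,c_n\in[-t_*,t_*]$, depending only on $N$, $\beta$ and $t_*$, with
\[
n\le C\Bigl(\frac\beta{t_*}+N\Bigr)N\log(2N)
\]
and the following property. If $S$ is a step such that
\begin{equation}\label{hyp}
\|\exp(\pm\beta\,\Xi(y))\|\le e^3\qquad\text{for }|y|\le e^7t_*^2,
\end{equation}
then
\[
\bigl\|S(c_1)\cdots S(c_n)-e^{\beta S'(0)}\bigr\|\le9e^{-N}.
\]
\end{prop}

\begin{proof}
Note first that $e^7t_*^2\le e^7/160^2<\frac14$, so the disc in \eqref{hyp} lies in the domain of $\Xi$. For $1\le j\le2N-1$ put
\[
t_j:=t_*\sin\frac{\pi j}{2N},\qquad(-1)^{j+1}\frac\beta{t_j}=n_j+\theta_j,
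\]
where $n_j\in\bZ$ and $|\theta_j|\le\frac12$. Our product is
\begin{equation}\label{formula}
\prod_{j=1}^{2N-1}\tilde G_j,\qquad\tilde G_j:=S(t_j)^{n_j}\,V_{3N}(t_j,\theta_j).
\end{equation}
It consists of $n=\sum_j(|n_j|+4J_{3N}+2)$ factors $S(c)$ with $|c|\le t_*$. Because $t_j\ge t_*\min(j,2N-j)/N$, we have $\sum_j1/t_j\le2N(1+\log N)/t_*$. Together with $J_{3N}\le CN\log(2N)$, this gives the bound on $n$.

Apply Proposition~\ref{interp} with $g=\exp(\beta\Xi)$, $y_*=t_*^2$, $M=e^3$ and $\rho=e^7$. Writing
\[
G_j:=g(t_j^2)^{(-1)^{j+1}}=S(t_j)^{n_j+\theta_j},
\]
we obtain
\[
\Bigl\|e^{\beta S'(0)}-\prod_{j=1}^{2N-1}G_j\Bigr\|\le8e^{-N}.
\]
By \eqref{hyp}, $\|G_j\|\le e^3$, and so $\|S(t_j)^{n_j}\|=\|G_jS(t_j)^{-\theta_j}\|\le e^4$. Proposition~\ref{fractional} gives $\|\tilde G_j-G_j\|\le e^{4-12N}$. In particular, $\|\tilde G_j\|\le e^4$. Replacing the factors one at a time,
\[
\Bigl\|\prod_j\tilde G_j-\prod_jG_j\Bigr\|\le(2N-1)\,e^{4(2N-2)}\,e^{4-12N}\le e^{-N}.\qedhere
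\]
\end{proof}

\begin{thm}\label{main}
For every $L\ge2$ and $N\in\bN$ there is a weighted word $w$ from the alphabet $[L]$, of length at most $CLN^2\log(2N)$, such that
\[
\bigl\|w(H)-e^{H_1+\cdots+H_L}\bigr\|\le9e^{-N}
\]
for every Banach algebra $\cB$ and all $H_1,\ldots,H_L\in\cB$ with $\sum_l\|H_l\|\le1$. In particular, $\Delta(w)\le9e^{-N}$.
\end{thm}

\begin{proof}
Use Proposition~\ref{assemble} with $\beta=1$, $t_*=\tau_{3N}$ and the step $S_2$ of Example~\ref{strang}. Condition \eqref{hyp} holds because $\|\Xi\|\le3$. We have $1/t_*\le C\log(2N)$, so $n\le CN^2\log(2N)$. Each factor $S_2(c_i)$ comes from a weighted word of length $2L$.
\end{proof}

\begin{rem}
Fix $L$ and let $\ell:=\log(1/\varepsilon)$ be large. By Theorem~\ref{main} and Remark~\ref{lower}, the least length of a weighted word with discrepancy at most $\varepsilon$ lies between constant multiples of $\ell/\log\ell$ and $\ell^2\log\ell$. We do not know the correct power of $\ell$. The constants in \eqref{formula} are large, and we make no claim that it competes with the usual formulas at moderate precision.
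\end{rem}

\section{Exact agreement of sub-word counts}

\begin{defn}
A weighted word $w$ has \emph{order} $k$ if $\langle w,v\rangle=1/|v|!$ whenever $|v|\le k$.
\end{defn}

The words of Theorem~\ref{main} satisfy these equations only approximately. To solve them exactly we use a different argument. Dud\'ik and Schulman \cite{DS} constructed distinct ordinary words with the same sub-word counts by repeatedly doubling the length up to which the counts agree. The point is that the errors enter linearly until that length has doubled. The same device works here.

\begin{thm}\label{exact}
For every $k\in\bN$ there is a weighted word from the alphabet $[L]$ that has order $k$ and length at most $Lk^{4+\log_2k}$.
\end{thm}

\begin{proof}
We first show that a word $w$ of order $m\ge1$ and length $n$ yields a word of order $2m+1$ and length at most $8(m+1)^2n$.

We work with formal series in the letters, modulo terms of degree at least $2m+2$. Let $H$ be the sum of the letters and let $\ad f:=Hf-fH$. Let $W(t)$ be the series of the word obtained by multiplying every weight of $w$ by $t\in\bR$. Its inverse is also the series of a word of length $n$, obtained by reversing the letters and negating the weights. We have
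\[
W(t)=e^{tH}(1+E(t)),\qquad E(t)=\sum_{j>m}t^jE_j,
\]
where $E_j$ is homogeneous of degree $j$. The product of any two terms of degree greater than $m$ vanishes. Therefore
\[
W(t)^{-1}W(t/2)^2=1+D(t),\qquad D(t):=(1+e^{-\frac t2\ad})E(t/2)-E(t).
\]
Write $D(t)=\sum_{j>m}t^jD_j$. Then $D_j$ equals $(2^{1-j}-1)E_j$ plus a real linear combination of the $\ad^iE_{j-i}$ with $i\ge1$. Since $2^{1-j}\ne1$, induction on $j$ shows that
\[
-E(1)=\sum_{(i,j)\in I}\alpha_{ij}\,\frac{\ad^iD_j}{i!}
\]
for some $\alpha\in\bR^I$, where $I:=\{(i,j):i\ge0,\ j>m,\ i+j\le2m+1\}$. The set $I$ has $d:=(m+1)(m+2)/2$ elements.

For $s,t\in\bR$ the series
\begin{equation}\label{corrector}
W(s)\,(1+D(t))^{\pm1}\,W(s)^{-1}=1\pm\sum_{(i,j)\in I}s^it^j\,\frac{\ad^iD_j}{i!}
\end{equation}
comes from a word of length $5n$. Put $\psi(s,t):=(s^it^j)_{(i,j)\in I}\in\bR^I$. The coordinates of $\partial_t\psi$ are linearly independent functions. We can thus choose points $(s_r,t_r)$, $1\le r\le d$, at which the vectors $\partial_t\psi$ form a basis of $\bR^I$. By the inverse function theorem, the image of
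\[
(t'_1,\ldots,t'_d)\mapsto\sum_{r=1}^d\bigl(\psi(s_r,t_r')-\psi(s_r,t_r)\bigr)
\]
contains a neighborhood of $0$. Multiplying all the arguments of $\psi$ by $\xi>0$ multiplies the $(i,j)$ coordinate by $\xi^{i+j}$. Hence every vector in $\bR^I$, and in particular $\alpha$, is a signed sum of $2d$ values of $\psi$.

It follows that $1-E(1)$ is a product of $2d$ series of the form \eqref{corrector}. Appending the corresponding words to $w$ gives a word with series $W(1)(1-E(1))=e^H$. Its length is $(1+10d)n\le8(m+1)^2n$, as required.

Now start from the word $(1,1)(2,1)\cdots(L,1)$, which has order $1$. After $r$ rounds the order is $2^{r+1}-1$ and the length is at most $L\prod_{i=1}^r(8\cdot4^i)=L\,2^{r(r+4)}$. Take $r=\lfloor\log_2k\rfloor$.
\end{proof}

\section{Example: evolution of a quantum system}\label{example}

Let $A_1,\ldots,A_L$ be bounded self-adjoint operators on a Hilbert space with $\sum_l\|A_l\|\le1$. Put $H_l:=-iA_l$, so that $e^{TH}$ is the evolution for time $T$ under the Hamiltonian $\sum_lA_l$. Every product formula is now unitary, so errors add when a formula is repeated. Repeating the word of Theorem~\ref{main} therefore simulates the evolution with $O(LT\ell^2\log\ell)$ factors, where $\ell:=\log(2T/\varepsilon)$. For long times we can remove almost one power of $\ell$ by starting from a better step.

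\begin{thm}\label{quantum}
For every $\eta>0$ there is a constant $C_\eta$ with the following property. Given $L\ge2$, $T\ge1$ and $0<\varepsilon\le\frac12$, there is a weighted word $w$ of length at most
\[
C_\eta\,L\,(T+\ell)\,\ell^{1+\eta},\qquad\ell=\log(2T/\varepsilon),
\]
such that $\|w(H)-e^{TH}\|\le\varepsilon$ for all $A_1,\ldots,A_L$ as above.
\end{thm}

\begin{proof}
Fix an even integer $p>1/\eta$. Suzuki \cite{Suzuki} showed that there is a palindromic sequence of real numbers $d_1,\ldots,d_q$, depending only on $p$, such that
\[
\prod_{r=1}^qS_2(d_rt)=e^{tH}+O(t^{p+1}).
\]
Put $\kappa:=\sum_r|d_r|\ge1$ and $S(t):=\prod_rS_2(d_rt/\kappa)$. By Example~\ref{strang}, $S$ is a step. We have $\Xi(0)=H/\kappa$, and $\Xi(y)-\Xi(0)$ vanishes to order at least $p/2$ at $0$. Its norm is at most $4$ for $|y|\le\frac14$, so the Schwarz lemma gives
\[
\|\Xi(y)-\Xi(0)\|\le4\,(4|y|)^{p/2},\qquad|y|\le\tfrac14 .
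\]

Choose
\begin{gather*}
N:=\lceil\log(18\kappa T/\varepsilon)\rceil,\qquad K:=\lceil\kappa T/N\rceil,\qquad\beta:=\kappa T/K\le N,\\
t_*:=\min\bigl\{\tau_{3N},\ \tfrac12e^{-7/2}(4N)^{-1/p}\bigr\}.
\end{gather*}
For $|y|\le e^7t_*^2$ we then have $\beta\|\Xi(y)-\Xi(0)\|\le1$. If $B$ is skew-adjoint, then $\|e^{B+F}\|\le e^{\|F\|}$ for every bounded operator $F$. Applying this with $B=\pm\beta\,\Xi(0)$ shows that \eqref{hyp} holds.

Proposition~\ref{assemble} now provides a unitary product $U$ of steps with $\|U-e^{TH/K}\|\le9e^{-N}$. Since $K\le2\kappa T$,
\[
\|U^K-e^{TH}\|\le9Ke^{-N}\le\varepsilon .
\]
Writing $C_p$ for constants that depend only on $p$, we have $1/t_*\le C_pN^{1/p}$. The number of steps in $U^K$ is thus at most
\[
C\Bigl(\frac{\kappa T}{t_*}+\kappa T+N\Bigr)N\log(2N)\le C_p\,(TN^{1/p}+N)\,N\log(2N).
\]
Each step consists of $2Lq$ exponentials, $N\le C_p\ell$, and $1/p<\eta$. The result follows.
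\end{proof}

\begin{rem}
The truncated Taylor series algorithm of \cite{Taylor} uses $O(T\ell/\log\ell)$ controlled applications of the summands, together with auxiliary qubits. For $T\ge\ell$, Theorem~\ref{quantum} matches this dependence on $T$ and $\varepsilon$ up to an arbitrarily small power of $\ell$, using nothing but the evolutions $e^{-icA_l}$ themselves.
\end{rem}

\end{document}
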